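# Gaussian fluctuations of the two-sample Wasserstein distance in dimensions five and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $p$-Wasserstein distance between two independent uniform samples of size $n$ on the $d$-dimensional flat torus or, equivalently, the optimal cost in the random Euclidean assignment problem. Our first main result is that, for every $d\ge5$ and $p\ge1$, the variance of the $p$th power of this distance is asymptotic to a positive multiple of $n^{-1-2p/d}$. Our second is a central limit theorem at this scale. The proofs also show that the rescaled edges of the optimal matching have bounded moments of order $2p$, although only their $p$th moment is minimised.

## 1. Introduction

The subject of this paper is the distribution of the two-sample statistic
$$
T_n:=W_p^p(\hat\mu_n,\hat\nu_n)=\min_{\pi}\frac1n\sum_{i=1}^n\|X_i-Y_{\pi(i)}\|^p. \tag{1}
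$$
Here $X_1,\dots,X_n,Y_1,\dots,Y_n$ are independent and uniform on $\mathbb R^d/\mathbb Z^d$, the empirical measures of the two samples are $\hat\mu_n$ and $\hat\nu_n$, and $\pi$ ranges over permutations. In statistics, the law of $T_n$ is a basic instance of the null distribution of the Wasserstein two-sample test (Ramdas, García Trillos and Cuturi, 2017). In probability and statistical physics, (1) is known as the Euclidean assignment, or bipartite matching, problem.

The mean of $T_n$, and of its analogue on the cube, has been studied for four decades (e.g. Ajtai, Komlós and Tusnády, 1984; Talagrand, 1992; Barthe and Bordenave, 2013; Goldman and Trevisan, 2021). It is of order $n^{-p/d}$ when $d\ge3$. Much less is known about fluctuations. On the line, limit laws follow from empirical process theory (del Barrio, Giné and Matrán, 1999). In general dimension, del Barrio and Loubes (2019) proved a central limit theorem for the quadratic cost at scale $n^{-1/2}$, but its limiting variance vanishes when the two populations coincide. For $p\le2$, the Poincaré inequality gives $\mathrm{Var}(T_n)=O(n^{-1-2(p-1)/d})$; see D'Achille, Mattesini and Trevisan (2026) and Feng (2026) for recent concentration and variance bounds for matching problems.

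Central limit theorems for optimal matchings are long-standing questions (see Chatterjee, 2014), and several have recently been answered. Mordant (2026) treats the assignment problem with independent costs, and Su (2026) treats tours and non-bipartite matchings in the plane. Closest to this paper is the work of Feng and Mordant (2026) on the fluctuations of the quadratic matching cost on the flat torus in dimensions two, three and four. To the best of our knowledge, when $d\ge5$ neither the limit law of $T_n$ nor the order of its variance was known for any $p\ge1$. We determine both, for all such $d$ and $p$.

The last step of our proof parallels the method by which Berrett and Samworth (2023) proved asymptotic normality of two-sample nearest neighbour statistics. They pass to 'semi-oracle' statistics, in which a sample is replaced by its population. They then Poissonise, truncate the distances involved, and split the result into contributions from cells with a sparse dependency graph (Baldi and Rinott, 1989). They do not consider transport costs, and for divergences their central limit theorem excludes the case of equal populations. We also Poissonise, truncate and split into cells, and we borrow the name semi-oracle for statistics in which a chosen fraction of the observations is averaged out. The obstacle is that truncation does not make a matching local, since moving one point can rearrange it along a very long alternating path.

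We overcome this with two inequalities that point in opposite directions. A semi-oracle is a *convex* function of the law of the averaged points in either sample. It is also *semiconcave* under displacement of those points, because the matching can be kept fixed. Together, these facts bound its second derivative by an operator resembling the inverse Laplacian, whose symbol is square integrable at the origin exactly when $d\ge5$. They also force all nearly optimal matchings, including local ones, to have nearly the same averaged gradient.

Several ingredients come from elsewhere. The convexity rests on the exchange property of valuated matroids and its link with tree metrics (Dress and Wenzel, 1992; Hirai and Murota, 2004). Marginal values serve as dual prices in Leonard (1983). Viewing squared Fourier coefficients as a measure is standard in noise sensitivity (Benjamini, Kalai and Schramm, 1999). The comparison of nearly optimal matchings is in the spirit of Aldous (2001), and penalising unmatched points follows Wästlund (2012). We prove the versions that we need.

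Section 2 states the main results. Sections 3, 4 and 5 describe the three steps on which they rest, concerning the variance, the long edges and localisation. Proofs and auxiliary lemmas are collected in Section 6.

The following notation is used throughout. A point $z$ of a torus is identified with a shortest representative in $\mathbb R^d$, whose Euclidean norm is $\|z\|$, and $B_x(r)$ is the closed ball of radius $r$ about $x$. We put $c(z):=\|z\|^p$ and, for $z\neq0$,
$$
c'(z):=p\|z\|^{p-2}z,\qquad w(z):=1+\|z\|^{p-2}+\|z\|^{p-1}.
$$
We write $\mathcal L(Z)$ for the law of $Z$ and $d_{\mathrm K}$ for the Kolmogorov distance. The letter $C$ denotes a positive constant that depends only on $d$, $p$ and any subscripts, and may change between appearances.

## 2. Main results

Fix $d\ge5$ and $p\in[1,\infty)$ for the rest of the paper.

**Theorem 1.** *There exists $\sigma^2=\sigma^2(d,p)\in(0,\infty)$ such that $n^{1+2p/d}\,\mathrm{Var}(T_n)\to\sigma^2$ as $n\to\infty$.*

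**Theorem 2.** *As $n\to\infty$,*
$$
d_{\mathrm K}\biggl(\mathcal L\Bigl(\frac{n^{1/2+p/d}(T_n-\mathbb ET_n)}{\sigma}\Bigr),N(0,1)\biggr)\to0.
$$

**Example 1.** When $p=1$, the bounded differences inequality shows that $W_1(\hat\mu_n,\hat\nu_n)$ fluctuates by $O(n^{-1/2})$. Its fluctuations are in fact Gaussian and of order $n^{-1/2-1/d}$.

**Example 2.** When $p=2$, the Poincaré inequality gives a variance bound of order $n^{-1-2/d}$, while the true order is $n^{-1-4/d}$.

The theorems concern samples of equal size from the uniform distribution on the torus. We do not treat boundaries or other densities, and we obtain neither a rate of convergence nor a closed form for $\sigma^2$.

From now on we dilate space by $L:=n^{1/d}$, and assume that $L\ge10$. The observations are then drawn from the uniform probability measure $\lambda$ on $\mathbb T:=\mathbb R^d/L\mathbb Z^d$, which has volume $n$, and we study
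$$
F:=\min_\pi\sum_{i=1}^nc(X_i-Y_{\pi(i)})=n^{1+p/d}T_n.
$$
We call the $X_i$ red and the $Y_j$ blue. The optimal permutation $\pi$ is almost surely unique (Lemma 9), and we write $u_i:=X_i-Y_{\pi(i)}$. The only earlier result on matching that we use is that, for $d\ge3$ and every $q\ge1$,
$$
\mathbb EW_q^q(\hat\mu_n,\lambda)\le C_q\qquad\text{and}\qquad\mathbb E\min_{\pi'}\sum_{i=1}^n\|X_i-Y_{\pi'(i)}\|^q\le C_qn. \tag{2}
$$
These bounds hold on the cube $[0,L]^d$ (Goldman and Trevisan, 2021), and distances on the torus are no larger.

Both theorems follow from an approximation of $F$ by a Poisson statistic of finite range. Extend the samples to infinite independent sequences, and let $M_1,M_2\sim\mathrm{Poi}(n)$ be independent of each other and of the data. Then $\eta_1:=\sum_{i\le M_1}\delta_{X_i}$ and $\eta_2:=\sum_{j\le M_2}\delta_{Y_j}$ are independent Poisson processes of unit intensity. For bounded measurable $h:\mathbb T^{a+b}\to\mathbb R$, define
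$$
I_{a,b}(h):=\frac1{a!\,b!}\int h\;d(\eta_1-dx)^{\otimes a}\,d(\eta_2-dx)^{\otimes b},
$$
where the product is expanded and all sums run over distinct points. For $a+b\ge1$, these multiple Wiener–Itô integrals are centred, and they are orthogonal for different $(a,b)$. If $h$ is symmetric within each colour, then
$$
\mathbb E\{I_{a,b}(h)^2\}=\frac1{a!\,b!}\int_{\mathbb T^{a+b}}h(z)^2\,dz \tag{3}
$$
(Last and Penrose, 2018, Chapter 12). A *local kernel* is a bounded, measurable, translation-invariant function on $(\mathbb R^d)^{a+b}$ that is symmetric within each colour and vanishes on tuples of sufficiently large diameter. For large $n$ it defines a function on $\mathbb T^{a+b}$.

**Proposition 3.** *For every $\delta>0$ there exist $K\in\mathbb N$ and local kernels $h_{a,b}$, not depending on $n$, such that $S_n:=\sum_{2\le a+b\le K}I_{a,b}(h_{a,b})$ satisfies*
$$
\limsup_{n\to\infty}\frac1n\mathbb E\{(F-\mathbb EF-S_n)^2\}\le\delta.
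$$

## 3. Variance

Let $\Gamma:=(2\pi/L)\mathbb Z^d$. For $\mathbf k=(k_1,\dots,k_n,l_1,\dots,l_n)\in\Gamma^{2n}$, define
$$
\hat F(\mathbf k):=\mathbb E\Bigl\{F\exp\Bigl(-\mathrm i\sum_ik_i\cdot X_i-\mathrm i\sum_jl_j\cdot Y_j\Bigr)\Bigr\}.
$$
Let $Q$ be the measure giving mass $|\hat F(\mathbf k)|^2/n$ to each $\mathbf k\ne0$, so that its total mass is $\mathrm{Var}(F)/n$. Write $N(\mathbf k)$ for the number of the $2n$ frequencies in $\mathbf k$ that are non-zero, and $N_r(\mathbf k)$ for the number whose norm lies in $(0,r]$. Since $F$ is translation invariant, the frequencies sum to zero on the support of $Q$. In particular, $Q(N=1)=0$.

Our first bounds involve the quantity
$$
A:=1+\mathbb E\|u_1\|^{2p},
$$
which is finite for each $n$ and will be bounded uniformly in Section 4.

**Proposition 4.**

*(i) $\int\|\mathbf k\|^2\,dQ\le CA$.*

*(ii) If $2\le K\le n/8$ and $r\in(0,1]$, then $Q(K\le N<2K,\ N_r>N/2)\le CAr^{d-4}$.*

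*(iii) If $K\ge1$, then $Q(N\ge K)\le CAK^{-1/3}$.*

Part (i) is the information used by the Poincaré inequality, and the gain comes from (ii). The condition $d\ge5$ enters through the estimate
$$
\sum_{k\in\Gamma:\,0<\|k\|\le r}\|k\|^{-4}\le Cnr^{d-4}. \tag{4}
$$
For $p=2$, the linearisation heuristic of Caracciolo et al. (2014) suggests that low frequencies contribute a variance of the order of this sum. When $d\le4$ the sum grows faster than $n$, so we do not expect Theorem 1 to hold there.

The next result shows that a semi-oracle provides a nearly optimal solution of the dual problem. For $m\in\{1,\dots,n\}$, write $\omega_m:=(X_{m+1},\dots,X_n,Y_1,\dots,Y_n)$.

**Proposition 5.** *Let $\varphi(x):=\mathbb E(F\mid\omega_m,X_1=x)-\mathbb E(F\mid\omega_m)$. There exist random variables $\gamma_1,\dots,\gamma_n$ such that:*

*(i) $\varphi(x)-\gamma_j\le c(x-Y_j)$ for all $x\in\mathbb T$ and all $j$;*

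*(ii) $\mathbb E\{\sum_i\varphi(X_i)-\sum_j\gamma_j\}\ge\mathbb EF-C(m-1)$;*

*(iii) for $q\in[1,2)$ and $\epsilon\in(0,1]$,*
$$
\Bigl[\frac1n\sum_{i=1}^n\mathbb E\bigl\{|\varphi(X_i)|^q+|\varphi(Y_i)|^q\bigr\}\Bigr]^{1/q}\le C_q\Bigl[\epsilon^{-d}\Bigl\{\int\min\Bigl(N,\frac nm\Bigr)dQ\Bigr\}^{1/2}+\epsilon A^{1/2}\Bigr].
$$

## 4. Long edges and truncation

For $\Lambda\ge1$, let $F_\Lambda$ be the optimal assignment cost when $c$ is replaced by $\min(c,\Lambda)$. Truncating the dual variables of Proposition 5 gives a lower bound on $F_\Lambda$, and hence a tail bound on the edge lengths. This bounds $A$ by a multiple of $A^{9/10}$, with the following consequence.

**Proposition 6.** *We have $A\le C$ and, for every $\Lambda\ge1$,*
$$
\mathbb E\sum_{i=1}^n\{c(u_i)-\Lambda\}_+\le\mathbb E(F-F_\Lambda)\le Cn\Lambda^{-9/8}.
$$

Proposition 5 also gives a lower bound on the variance, because a nearly constant function cannot be nearly optimal in the dual problem.

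**Corollary 7.** *We have $n/C\le\mathrm{Var}(F)\le Cn$.*

## 5. Localisation

Call $U'$ a *local field* if $U'=\Xi(\zeta)$, where $\zeta$ is the coloured configuration of the points other than $X_1$, translated by $-X_1$. Here $\Xi$ is a bounded, measurable, $\mathbb R^d$-valued function that depends only on the points in some cube $[-R,R]^d$, and neither $\Xi$ nor $R$ depends on $n$. Let $\kappa$ be the $N(0,2I_d)$ density, so that convolution with $\kappa$ multiplies the Fourier coefficient at $k$ by $e^{-\|k\|^2}$.

**Proposition 8.** *For every $\delta>0$ there is a local field $U'$ such that, with $m:=\lfloor n/2\rfloor$ and $V(x):=\mathbb E(\nabla_{X_1}F-U'\mid\omega_m,X_1=x)$,*
$$
\limsup_{n\to\infty}\mathbb E\int\|\kappa*V\|^2\,d\lambda\le\delta.
$$

This does not assert that the optimal matching is itself locally determined. It controls only the Fourier coefficients of $F$ that involve boundedly many points and whose largest frequency is neither very large nor very small. By Propositions 4 and 6, these carry almost all of the variance.

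## 6. Proofs

### 6.1. Proof of Proposition 4 on the distribution of the variance

Part (i) follows from Parseval's identity and Lemma 9(ii), since
$$
n\int\|\mathbf k\|^2dQ=\mathbb E\|\nabla F\|^2=2np^2\,\mathbb E\|u_1\|^{2p-2}.
$$

For (ii), put $m:=\lfloor n/(4K)\rfloor$, so that $m\ge\max\{2,n/(8K)\}$. Let $\mathbb E'$ denote expectation conditional on $(X_i,Y_i)_{i>m}$, and define
$$
G_X(x):=\mathbb E'(F\mid X_1=x),\qquad G_{XX}(x,x'):=\mathbb E'(F\mid X_1=x,X_2=x'),
$$
$$
G_{XY}(x,y):=\mathbb E'(F\mid X_1=x,Y_1=y),
$$
with $G_Y$ and $G_{YY}$ defined analogously. Set
$$
\bar w(x):=\mathbb E'\{w(u_1)\mid X_1=x\}+\mathbb E'\{w(u_{\pi^{-1}(1)})\mid Y_1=x\}.
$$
By Lemma 9 and Jensen's inequality, $\|\nabla G_X\|+\|\nabla G_Y\|\le p\bar w$ almost everywhere, and $\mathbb E\int\bar w^2d\lambda\le CA$.

Let $\mathcal V\subseteq L^2(\lambda)$ be the space of real trigonometric polynomials with frequencies in $\{k\in\Gamma:0<\|k\|\le r\}$. If this set is empty then (ii) is trivial. For $g,g'\in\mathcal V$, put $v_g:=\nabla\Delta^{-1}g$, so that $\operatorname{div}v_g=g$, and define
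$$
B[g,g']:=\int\bar w\,\bigl(v_g\cdot v_{g'}+\nabla v_g:\nabla v_{g'}\bigr)\,d\lambda,
$$
where the colon is the entrywise inner product. This form is positive definite. For a kernel $G$, write $G[g,g']:=\iint G(x,y)g(x)g'(y)\,d\lambda(x)\,d\lambda(y)$.

*To bound the second derivative.* Fix $g,g'\in\mathcal V$. Let $\phi(t)$ be the $\mathbb E'$-expectation of $F$ after $X_i$ is moved to $X_i+tv_g(X_i)$ and $Y_i$ to $Y_i+tv_{g'}(Y_i)$, for all $i\le m$. Keep the original optimal permutation and apply Lemma 9(i). The linear terms at $t$ and $-t$ cancel, so for small $t$,
$$
\phi(t)+\phi(-t)-2\phi(0)\le Ct^2m\int\bar w\,(\|v_g\|^2+\|v_{g'}\|^2)\,d\lambda. \tag{5}
$$
For small $t$, a moved red point has a density with respect to $\lambda$ that is smooth in $(t,x)$. Its first two $t$-derivatives at zero are $-g$ and $D_g:=\sum_{\alpha,\beta}\partial_\alpha\partial_\beta(v_{g,\alpha}v_{g,\beta})$. Hence $\phi$ is smooth near zero, and differentiating the product density gives
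$$
\phi''(0)=m(m-1)\bigl(G_{XX}[g,g]+G_{YY}[g',g']\bigr)+2m^2G_{XY}[g,g']+m\int(G_XD_g+G_YD_{g'})\,d\lambda.
$$
One integration by parts shows that $|\int G_XD_g\,d\lambda|\le C\int\bar w\|v_g\|\|\nabla v_g\|\,d\lambda\le CB[g,g]$, and similarly for $G_Y$. With (5), this yields
$$
(m-1)\bigl(G_{XX}[g,g]+G_{YY}[g',g']\bigr)+2mG_{XY}[g,g']\le C\bigl(B[g,g]+B[g',g']\bigr). \tag{6}
$$
By Lemma 10, $G_{XX}$ and $G_{YY}$ are positive semidefinite on $\mathcal V$. It follows that each $G\in\{G_{XX},G_{XY},G_{YY}\}$ satisfies
$$
|G[g,g']|\le\frac CmB[g,g]^{1/2}B[g',g']^{1/2}. \tag{7}
$$
For $G_{XX}$ and $G_{YY}$, set one function to zero in (6) and use Cauchy–Schwarz. For $G_{XY}$, discard the two non-negative terms, replace $(g,g')$ by $(sg,\pm g'/s)$, and optimise over $s>0$.

*To bound the Hilbert–Schmidt norm.* Take an orthonormal basis of $\mathcal V$ that diagonalises $B$, with eigenvalues $b_\alpha$. By (7), the entries of $G$ in this basis are $b_\alpha^{1/2}S_{\alpha\beta}b_\beta^{1/2}$, where $\|S\|_{\mathrm{op}}\le C/m$. Therefore
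$$
\|G\|_{\mathrm{HS}(\mathcal V)}^2\le\frac12\sum_{\alpha,\beta}(b_\alpha^2+b_\beta^2)S_{\alpha\beta}^2\le\frac C{m^2}\|B\|_{\mathrm{HS}(\mathcal V)}^2.
$$
Since $r\le1$, the $(k,k')$ entry of $B$ in the basis of complex exponentials has modulus at most $2|\widehat{\bar w}(k-k')|/(\|k\|\|k'\|)$. We now use $2\|k\|^{-2}\|k'\|^{-2}\le\|k\|^{-4}+\|k'\|^{-4}$, Parseval's identity and (4) to obtain
$$
\mathbb E\|G\|^2_{\mathrm{HS}(\mathcal V)}\le\frac{CAnr^{d-4}}{m^2}. \tag{8}
$$

*To pass to $Q$.* When $G=G_{XX}$, the left-hand side of (8) is the sum of $|\hat F(\mathbf k)|^2$ over those $\mathbf k$ with
$$
0<\|k_1\|,\|k_2\|\le r,\qquad k_3=\dots=k_m=0,\qquad l_1=\dots=l_m=0.
$$
The other two kernels correspond to analogous patterns. Now $\hat F$ is invariant under permutations within each colour. Fix $\mathbf k$ with $K\le N<2K$, having $a_r$ red and $b_r$ blue frequencies with norm in $(0,r]$, and permute each colour uniformly at random. Given the frequencies in the two distinguished positions, a union bound shows that all other non-zero frequencies avoid the first $m$ positions of their colour with probability at least $1-Nm/n\ge1/2$. The three patterns therefore have probabilities at least
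$$
\frac{a_r(a_r-1)}{2n^2},\qquad\frac{a_rb_r}{2n^2},\qquad\frac{b_r(b_r-1)}{2n^2}.
$$
Counting the middle one twice, these add up to $N_r(N_r-1)/(2n^2)$. If $N_r>N/2$, then $N_r\ge2$, and this is at least $K^2/(16n^2)$. Thus
$$
\frac{K^2}{16n}\,Q(K\le N<2K,\ N_r>N/2)\le\frac{CAnr^{d-4}}{m^2},
$$
and (ii) follows from $m\ge n/(8K)$.

For (iii), first let $2\le K\le n/8$ and take $r:=K^{-1/3}$. If $N\ge K$ and $N_r\le N/2$, then $\|\mathbf k\|^2\ge Kr^2/2$. By (i) and (ii),
$$
Q(K\le N<2K)\le CA\{r+(Kr^2)^{-1}\}\le CAK^{-1/3}.
$$
If $K>n/8$, then $N\ge K$ implies $\|\mathbf k\|^2\ge K(2\pi/L)^2\ge K^{1-2/d}/C$, so (i) gives the same bound. Summing over dyadic ranges, and recalling that $Q(N=1)=0$, proves (iii). ∎

### 6.2. Proof of Proposition 5 on dual variables

Let $\beta_j$ be the optimal cost of matching $X_2,\dots,X_n$ with the blue points other than $Y_j$. Define
$$
\psi(x):=\min_j\{c(x-Y_j)+\beta_j\}, \tag{9}
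$$
which is the value of $F$ when $X_1$ is replaced by $x$. Put $\bar\psi(x):=\mathbb E\{\psi(x)\mid\omega_m\}$, so that $\varphi=\bar\psi-\mathbb E(F\mid\omega_m)$, and set $\gamma_j:=\mathbb E(\beta_j-F\mid\omega_m)$. Part (i) follows by taking conditional expectations in $\psi(x)-\beta_j\le c(x-Y_j)$.

For (ii), Lemma 11 gives $\sum_i\psi(X_i)-\sum_j\beta_j=F$. We have $\mathbb E\bar\psi(X_i)=\mathbb E\psi(X_i)$ for $i>m$, and $\mathbb E\bar\psi(X_i)=\mathbb EF=\mathbb E\psi(X_1)$ for $i\le m$. By exchangeability of $X_2,\dots,X_n$,
$$
\mathbb EF-\mathbb E\Bigl\{\sum_i\varphi(X_i)-\sum_j\gamma_j\Bigr\}=(m-1)\,\mathbb E\{\psi(X_2)-F\}=\frac{(m-1)n}{n-1}\,\mathbb E\int\psi\,d(\hat\mu_n-\lambda).
$$
Let $\rho(x)$ be the largest value of $\|x-Y_j\|$ over minimisers $j$ in (9), so that $\rho(X_1)=\|u_1\|$ almost surely. Using a minimiser for $x$ at another point $x'$ gives
$$
\psi(x')\le\psi(x)+2^p\{\|x-x'\|^p+\rho(x)^p\}.
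$$
Integrate this against an optimal coupling of $\lambda$ and $\hat\mu_n$. By (2), $\mathbb E\int\psi\,d(\hat\mu_n-\lambda)\le C$, which proves (ii).

For (iii), put $\ell:=1+\rho^{p-1}$, so that $\mathbb E\int\ell^2d\lambda\le CA$. By Lemma 9(i),
$$
\psi(x')\le\psi(x)+C\ell(x)\|x-x'\|\qquad\text{whenever }\|x-x'\|\le2. \tag{10}
$$
We claim that $\ell(x)\le C\int_{B_x(2)}\ell(z)\,dz$ for every $x$. This is clear if $\rho(x)\le1$. Otherwise, let $j$ attain $\rho(x)$, and let $x_1$ be the point at distance one from $x$ on a shortest path to $Y_j$. For $z\in B_{x_1}(1/2)$ we have $\|z-Y_j\|\le\rho(x)-1/2$, so $\psi(z)\le\psi(x)-\rho(x)^{p-1}/2$. Also $\psi(x)\le\psi(z)+C\ell(z)$ by (10). Hence $\rho(x)^{p-1}\le C\ell(z)$ throughout $B_{x_1}(1/2)$, and the claim follows.

By (10) and the claim, $\psi$ is Lipschitz on each ball $B_z(1)$ with constant $C\int_{B_z(3)}\ell$. Write $\bar\ell:=\mathbb E(\ell\mid\omega_m)$, and let $h_\epsilon(z)$ denote the average of a function $h$ over $B_z(\epsilon)$. Taking conditional expectations, we obtain
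$$
|\varphi(z)|\le|\varphi|_\epsilon(z)+C\epsilon\,\bar\ell_3(z)\qquad\text{for all }z\in\mathbb T. \tag{11}
$$
For any non-negative random function $h$ and any $\epsilon\le3$, Jensen's and Hölder's inequalities give
$$
\frac1n\sum_i\mathbb E\{h_\epsilon(X_i)^q\}\le\frac C{\epsilon^d}\,\mathbb E\int h(x)^q\,\#\{i:X_i\in B_x(3)\}\,d\lambda(x)\le\frac{C_q}{\epsilon^d}\Bigl(\mathbb E\int h^2d\lambda\Bigr)^{q/2}, \tag{12}
$$
because the count is binomial with bounded mean. The same holds for the $Y_i$.

Finally, $\mathbb E\int\varphi^2d\lambda$ is the sum of $|\hat F(\mathbf k)|^2$ over $\mathbf k$ with $k_1\ne0$ and $k_2=\dots=k_m=0$. Under a random permutation of the red frequencies, this pattern has probability at most $N/n$. It also has probability at most $1/m$, being one of $m$ disjoint and equally likely patterns. Thus $\mathbb E\int\varphi^2d\lambda\le\int\min(N,n/m)\,dQ$, and (iii) follows from (11) and (12). ∎

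### 6.3. Proofs of Proposition 6 and Corollary 7 on truncation and the order of the variance

*Proof of Proposition 6.* The first inequality in the display holds because $F_\Lambda\le\sum_i\min\{c(u_i),\Lambda\}$.

For the second, apply Proposition 5 with $m:=\lceil n\Lambda^{-9/8}\rceil$. By Proposition 4(iii),
$$
\int\min(N,n/m)\,dQ\le CA(n/m)^{2/3}\le CA\Lambda^{3/4}.
$$
Taking $\epsilon=1$ and $q=19/10$ in Proposition 5(iii) therefore gives
$$
\Bigl\{\frac1n\sum_i\mathbb E|\varphi(X_i)|^{19/10}\Bigr\}^{10/19}\le CA^{1/2}\Lambda^{3/8}. \tag{13}
$$
Let $\Pi$ be the projection of $\mathbb R$ onto $[-\Lambda/2,\Lambda/2]$, and let $\Theta(t):=t-\Pi(t)$. Both functions are non-decreasing and 1-Lipschitz. By Proposition 5(i), $\Pi(\varphi(X_i))-\Pi(\gamma_j)\le\min\{c(X_i-Y_j),\Lambda\}$ for all $i,j$. Hence
$$
F_\Lambda\ge\Bigl\{\sum_i\varphi(X_i)-\sum_j\gamma_j\Bigr\}-\Bigl\{\sum_i\Theta(\varphi(X_i))-\sum_j\Theta(\gamma_j)\Bigr\}. \tag{14}
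$$
By (2), there is a random permutation $\pi'$ for which $\Delta_i:=c(X_i-Y_{\pi'(i)})$ satisfies $\mathbb E\sum_i\Delta_i^{19}\le Cn$. Since $\gamma_{\pi'(i)}\ge\varphi(X_i)-\Delta_i$,
$$
\Theta(\varphi(X_i))-\Theta(\gamma_{\pi'(i)})\le\Delta_i\mathbf 1_{\{|\varphi(X_i)|+\Delta_i>\Lambda/2\}}\le C\Lambda^{-9/5}\Delta_i\{|\varphi(X_i)|+\Delta_i\}^{9/5}.
$$
By (13) and Hölder's inequality with exponents $19$ and $19/18$, the second bracket in (14) has expectation at most
$$
Cn\Lambda^{-9/5}(A^{1/2}\Lambda^{3/8})^{9/5}=CnA^{9/10}\Lambda^{-9/8}.
$$
Together with Proposition 5(ii), this shows that $\mathbb E(F-F_\Lambda)\le CnA^{9/10}\Lambda^{-9/8}$ for all $\Lambda\ge1$. Using (2) for the range $\Lambda<1$, we conclude that
$$
A=1+2\int_0^\infty\mathbb E\{c(u_1)-\Lambda\}_+\,d\Lambda\le C+CA^{9/10}.
$$
As $A$ is finite, it follows that $A\le C$. ∎

*Proof of Corollary 7.* The upper bound is Proposition 4(iii) with $K=1$. For the lower bound, Proposition 5(i) gives $\gamma_j\ge\varphi(Y_j)$. Lemma 9(iii) and parts (ii) and (iii) of Proposition 5, with $q=1$ and $m=\lceil\epsilon n\rceil$, then yield
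$$
\frac1C\le\frac{\mathbb EF}n\le C\Bigl[\epsilon+\epsilon^{-d}\Bigl\{\frac{\mathrm{Var}(F)}{\epsilon n}\Bigr\}^{1/2}\Bigr].
$$
It remains to fix $\epsilon$ small enough, depending only on $d$ and $p$. ∎

### 6.4. Proof of Proposition 8 on localisation

Fix $\Lambda\ge1$. For a partial matching $\mathcal M$ of red with blue points, define
$$
\operatorname{cost}(\mathcal M):=n\Lambda+\sum_{(i,j)\in\mathcal M}\{c(X_i-Y_j)-\Lambda\},
$$
so that $F_\Lambda=\min_{\mathcal M}\operatorname{cost}(\mathcal M)$. Put $U_i(\mathcal M):=c'(X_i-Y_j)$ if $(i,j)\in\mathcal M$, and $U_i(\mathcal M):=0$ if $X_i$ is unmatched.

*Two nearly optimal matchings.* Let $\mathcal M_0$ be the optimal perfect matching for $F$. Then $\operatorname{cost}(\mathcal M_0)=F$ and $U_1(\mathcal M_0)=\nabla_{X_1}F$.

To construct the second matching, place a grid of $\lfloor L/R\rfloor^d$ disjoint cubes of side $R$ in $\mathbb T$, translated by an independent uniform vector. They cover a proportion $\theta_n\to1$ of the torus. In each cube choose a partial matching that minimises $\sum\{c(X_i-Y_j)-\Lambda\}$, breaking ties uniformly at random. Let $\mathcal M_1$ be the union of these matchings. All of its edges have cost at most $\Lambda$.

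An edge of an optimal partial matching for $F_\Lambda$ has length at most $\Lambda^{1/p}$. It therefore lies within one cube with probability at least $\theta_n(1-d\Lambda^{1/p}/R)$, and deleting it increases the cost by at most $\Lambda$. We can thus fix $R=R(\Lambda)$ such that, for all large $n$,
$$
\mathbb E\operatorname{cost}(\mathcal M_s)\le\mathbb EF_\Lambda+Cn\Lambda^{-9/8}\qquad\text{for }s=0,1, \tag{15}
$$
where the case $s=0$ is Proposition 6.

For $1\le t\le\Lambda$ we have $\sum_{\mathcal M_1}\{c(X_i-Y_j)-t\}_+\le\operatorname{cost}(\mathcal M_1)-F_t$. By (15) and Proposition 6, this has expectation at most $Cnt^{-9/8}$. The sum vanishes for $t>\Lambda$, and has expectation at most $Cn$ for $0\le t<1$. Integrating over $t$, and using $A\le C$ when $s=0$, we obtain
$$
\mathbb E\sum_{(i,j)\in\mathcal M_s}c(X_i-Y_j)^2\le Cn\qquad\text{for }s=0,1. \tag{16}
$$

The point $X_1$ is covered with probability $\theta_n$, and given that it is covered, its position within its cube is uniform. Hence the average of $U_1(\mathcal M_1)$ over the translation and the tie-breaking equals $\theta_nU'$ for a local field $U'$. Since $U'$ is bounded, it suffices to prove the proposition with $V$ replaced by
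$$
\tilde V(x):=\mathbb E\{U_1(\mathcal M_0)-U_1(\mathcal M_1)\mid\omega_m,X_1=x\}.
$$

*Comparison of their gradients.* Let $v:=\kappa*\bigl(\kappa*\tilde V/\|\kappa*\tilde V\|\bigr)$, with $0/0:=0$. This smooth field is $\omega_m$-measurable and satisfies
$$
\|v\|\le1,\qquad\|\nabla v\|\le C,\qquad\int\tilde V\cdot v\,d\lambda=\int\|\kappa*\tilde V\|\,d\lambda.
$$
Choose $t_0=t_0(d)\in(0,1]$ such that $t_0\|\nabla v\|\le1/2$. For $|t|\le t_0$, let $F_\Lambda^{(t)}$ be the value of $F_\Lambda$ after $X_i$ is moved to $X_i+tv(X_i)$ for all $i\le m$. Use $\mathcal M_0$ as a competitor for $F_\Lambda^{(-t)}$ and $\mathcal M_1$ as a competitor for $F_\Lambda^{(t)}$. By Lemma 9(i) and (iii), (15) and the exchangeability of $X_1,\dots,X_m$,
$$
\mathbb E\bigl(F_\Lambda^{(t)}+F_\Lambda^{(-t)}-2F_\Lambda\bigr)\le-tm\,\mathbb E\int\|\kappa*\tilde V\|\,d\lambda+Cn(\Lambda^{-9/8}+t^2). \tag{17}
$$

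For a bound in the other direction, put $\chi(x):=\mathbb E(F_\Lambda\mid\omega_m,X_1=x)$ and $J(t):=\int\chi(x+tv(x))\,d\lambda(x)$. By Lemma 10,
$$
\mathbb E\bigl(F_\Lambda^{(\pm t)}-F_\Lambda\bigm|\omega_m\bigr)\ge m\{J(\pm t)-J(0)\}.
$$
The map $x\mapsto x+tv(x)$ is a diffeomorphism, and a change of variables gives
$$
J'(t)=\int\nabla\chi\cdot v_t\,d\lambda,\qquad\text{where}\quad v_t(x+tv(x)):=\frac{v(x)}{\det\{I_d+t\nabla v(x)\}}.
$$
Since $\sup_x\|v_t(x)-v(x)\|\le C|t|$, it follows that $|J(t)+J(-t)-2J(0)|\le Ct^2\int\|\nabla\chi\|\,d\lambda$. As in Lemma 9(ii), $\nabla_{X_i}F_\Lambda=U_i(\mathcal M)$ almost surely for an optimal $\mathcal M$. Hence $\sum_i\|\nabla_{X_i}F_\Lambda\|\le p(n+F)$, so that $\mathbb E\int\|\nabla\chi\|\,d\lambda\le C$. The left-hand side of (17) is therefore at least $-Cnt^2$. Taking $t:=t_0\Lambda^{-9/16}$ gives
$$
\mathbb E\int\|\kappa*\tilde V\|\,d\lambda\le C\Lambda^{-9/16}.
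$$

Finally, $q:=2+1/p$ satisfies $(p-1)q\le2p$. By (16) and Jensen's inequality, $\mathbb E\int\|\kappa*\tilde V\|^qd\lambda\le C$. The constants in these two bounds do not depend on $\Lambda$. The result follows on interpolating between them and taking $\Lambda$ large. ∎

### 6.5. Proofs of Proposition 3 and Theorems 1 and 2 on asymptotic normality

*Proof of Proposition 3.* Fix $a,b\ge0$ with $N:=a+b\ge2$. Let $\mathcal H:=\{\mathbf k\in(\mathbb R^d)^N:\sum_ik_i=0\}$, with Lebesgue measure in the coordinates $k_2,\dots,k_N$. Put $\mathcal H_n:=\mathcal H\cap\Gamma^N$, and let $\mathcal H_n^*$ consist of those tuples in $\mathcal H_n$ with no zero entry. We regard such a tuple as an element of $\Gamma^{2n}$ by assigning its entries to $X_1,\dots,X_a,Y_1,\dots,Y_b$ and zero to all other points. Define
$$
f_n(\mathbf k):=n^{N-1}\hat F(\mathbf k)\mathbf 1_{\{\mathbf k\in\mathcal H_n^*\}},\qquad\|f\|_n^2:=n^{1-N}\sum_{\mathbf k\in\mathcal H_n}|f(\mathbf k)|^2.
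$$
Thus $\|f\|_n^2$ is a Riemann sum for $(2\pi)^{-d(N-1)}\int_{\mathcal H}|f|^2$. If $f$ is bounded with compact support, then the contribution from $\mathcal H_n\setminus\mathcal H_n^*$ tends to zero.

*Fourier coefficients of a local field.* Suppose that $a\ge1$ and let $U'=\Xi(\zeta)$ be a local field. Let $\zeta_n$ consist of $n-a$ red and $n-b$ blue independent uniform points. For $z_2,\dots,z_N$, of which $z_2,\dots,z_a$ are red and the rest are blue, define
$$
\xi_n(z_2,\dots,z_N):=\sum_{S\subseteq\{2,\dots,N\}}(-1)^{N-1-|S|}\,\mathbb E\,\Xi\bigl(\zeta_n\cup\{z_j:j\in S\}\bigr).
$$
This vanishes unless every $z_j$ lies in $[-R,R]^d$. On that cube, $\zeta_n$ converges in total variation to a pair of Poisson processes, so $\xi_n$ converges uniformly to a bounded, compactly supported function $\xi$. Each term with $S\ne\{2,\dots,N\}$ is free of some $z_j$, and so contributes nothing to a Fourier coefficient with $k_j\ne0$. Consequently, uniformly over $\mathbf k\in\mathcal H_n^*$,
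$$
n^{N-1}\widehat{U'}(\mathbf k)=\int\xi_n(z)\,e^{-\mathrm i\sum_{j\ge2}k_j\cdot z_j}\,dz=\hat\xi(\mathbf k)+o(1),
$$
where the Fourier transform $\hat\xi$ is continuous and does not depend on $n$.

The corresponding coefficient of $\nabla_{X_1}F$ is $\mathrm ik_1\hat F(\mathbf k)$. Both fields are symmetric in $X_2,\dots,X_n$ and in $Y_1,\dots,Y_n$. There are $\binom{n-m}{a-1}\binom nb\ge n^{N-1}/C_N$ ways to place $k_2,\dots,k_N$, in order, among the coordinates of $\omega_m$. With $V$ as in Proposition 8, Parseval's identity therefore gives
$$
n^{1-N}\sum_{\mathbf k\in\mathcal H_n^*}e^{-2\|k_1\|^2}\bigl\|\mathrm ik_1f_n(\mathbf k)-n^{N-1}\widehat{U'}(\mathbf k)\bigr\|^2\le C_N\,\mathbb E\int\|\kappa*V\|^2d\lambda. \tag{18}
$$

*Approximation by a local kernel.* Fix $\epsilon>0$. For $r\in(0,1)$, let $\mathcal D:=\{\mathbf k\in\mathcal H:r<\max_i\|k_i\|\le1/r\}$. There are $\binom na\binom nb$ placements of each tuple in $\Gamma^{2n}$, so Proposition 4(i) and (ii), together with $A\le C$, give $\|f_n\mathbf 1_{\mathcal D^c}\|_n^2\le C_Nr$ for large $n$. Fix $r$ such that $C_Nr\le\epsilon$.

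Partition $\mathcal D$ into $\mathcal D_1,\dots,\mathcal D_N$ according to the first index that attains the maximum. When $a\ge1$, the function $\phi_1:=-\mathrm ik_1\cdot\hat\xi/\|k_1\|^2$ satisfies
$$
|f_n-\phi_1|\le r^{-1}\|\mathrm ik_1f_n-\hat\xi\|\qquad\text{on }\mathcal D_1.
$$
By (18) and Proposition 8, we may choose $U'$ such that $\limsup_n\|(f_n-\phi_1)\mathbf 1_{\mathcal D_1}\|_n^2\le\epsilon/N$. Relabelling the points, and exchanging the colours where necessary, gives such a function $\phi_i$ on every $\mathcal D_i$, including when $a=0$.

The function $\phi:=\sum_i\phi_i\mathbf 1_{\mathcal D_i}$ is bounded, compactly supported and continuous almost everywhere, and $\limsup_n\|f_n-\phi\|_n^2\le2\epsilon$. By Plancherel's theorem, we can choose $h\in C_c^\infty((\mathbb R^d)^{N-1})$ with $\int_{\mathcal H}|\phi-\hat h|^2\le\epsilon$. The Riemann sums of $|\phi-\hat h|^2$ converge, since $\hat h$ decays rapidly. Hence $\limsup_n\|f_n-\hat h\|_n^2\le6\epsilon$.

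Regard $h$ as the translation-invariant kernel $h(z_2-z_1,\dots,z_N-z_1)$, and let
$$
g_n(z):=\sum_{\mathbf k\in\mathcal H_n^*}\hat F(\mathbf k)e^{\mathrm i\sum_jk_j\cdot z_j}.
$$
This is the kernel of order $(a,b)$ in the Hoeffding decomposition of $F$. It is bounded, real and symmetric within each colour, and it integrates to zero in each variable. By Parseval's identity,
$$
\limsup_{n\to\infty}\frac1n\int_{\mathbb T^N}|g_n-h|^2dz=\limsup_{n\to\infty}\|f_n-\hat h\|_n^2\le6\epsilon. \tag{19}
$$
Taking the real part of $h$ and symmetrising within colours cannot increase the left-hand side. We may therefore assume that $h$ is a local kernel.

*Poissonisation.* Let $H_{a,b}(s,t)$ be the sum of $g_n(X_{i_1},\dots,X_{i_a},Y_{j_1},\dots,Y_{j_b})$ over $i_1<\dots<i_a\le s$ and $j_1<\dots<j_b\le t$. Since $g_n$ integrates to zero in each variable, distinct summands are orthogonal, and $I_{a,b}(g_n)=H_{a,b}(M_1,M_2)$. As $M_1/n$ and $M_2/n$ tend to one in every $L^q$, the expected number of summands appearing in exactly one of $H_{a,b}(n,n)$ and $H_{a,b}(M_1,M_2)$ is $o(n^N)$. By Corollary 7,
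$$
\mathbb E\bigl[\{H_{a,b}(n,n)-I_{a,b}(g_n)\}^2\bigr]=o(1)\,\mathbb E\{H_{a,b}(n,n)^2\}=o(n). \tag{20}
$$
Finally, Proposition 4(iii) gives
$$
\frac1n\mathbb E\Bigl[\Bigl\{F-\mathbb EF-\sum_{2\le a+b\le K}H_{a,b}(n,n)\Bigr\}^2\Bigr]\le CK^{-1/3}.
$$
We first choose $K$ large, and then apply (3), (19) and (20) to each of the finitely many pairs $(a,b)$, with $\epsilon$ sufficiently small. ∎

*Proof of Theorems 1 and 2.* Given $\delta>0$, let $S_n$ be as in Proposition 3. By (3) and translation invariance, $\mathrm{Var}(S_n)/n$ equals a constant $\sigma_\delta^2$ for all large $n$. Every limit point of $\{\mathrm{Var}(F)/n\}^{1/2}$ lies within $\delta^{1/2}$ of $\sigma_\delta$. Since $\delta$ is arbitrary, $\mathrm{Var}(F)/n$ has a limit $\sigma^2$, and $\sigma_\delta\to\sigma$ as $\delta\to0$. By Corollary 7, $0<\sigma<\infty$. This proves Theorem 1.

Now take $\delta$ small enough that $\sigma_\delta>0$. Partition $\mathbb T$ into $\lfloor L\rfloor^d$ congruent cubic cells, and decompose each integral in $S_n$ according to the cell containing its first argument. The contribution of a cell is centred, depends only on the Poisson points within a fixed distance of it, and is bounded by a fixed polynomial in their number. The contributions therefore have bounded third moments and a dependency graph of bounded degree.

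We use Theorem 2.7 of Chen and Shao (2004): if $W=\sum_{i=1}^JW_i$ has unit variance, the $W_i$ are centred with $\mathbb E|W_i|^3\le\theta^3$, and they have a dependency graph of degree at most $D$, then $d_{\mathrm K}(\mathcal L(W),N(0,1))\le C_DJ\theta^3$. Here $J\le n$ and $\theta=O(n^{-1/2})$, so $n^{-1/2}S_n$ converges in distribution to $N(0,\sigma_\delta^2)$. For every $t\in\mathbb R$, it follows that
$$
\limsup_{n\to\infty}\Bigl|\mathbb Ee^{\mathrm it(F-\mathbb EF)/n^{1/2}}-e^{-t^2\sigma_\delta^2/2}\Bigr|\le|t|\delta^{1/2}.
$$
Letting $\delta\to0$ shows that $n^{-1/2}(F-\mathbb EF)$ converges in distribution to $N(0,\sigma^2)$. The limit is continuous, so Theorem 2 follows. ∎

### 6.6. Auxiliary lemmas

**Lemma 9.**

*(i) If $z\in\mathbb T$ and $\|h\|\le2$, then $c(z+h)\le c(z)+C(1+\|z\|^{p-1})\|h\|$. If also $z\ne0$, then*
$$
c(z+h)\le c(z)+c'(z)\cdot h+Cw(z)\|h\|^2.
$$

*(ii) The function $F$ is Lipschitz. Almost surely, the optimal permutation is unique and $\nabla_{X_i}F=-\nabla_{Y_{\pi(i)}}F=c'(u_i)$.*

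*(iii) We have $\mathbb EF\ge n/C$ and $\mathbb E\{w(u_1)^2\}\le CA$. Every random partial matching $\mathcal M$ satisfies*
$$
\mathbb E\sum_{(i,j)\in\mathcal M}w(X_i-Y_j)\le Cn+C\,\mathbb E\sum_{(i,j)\in\mathcal M}c(X_i-Y_j).
$$

*Proof.* (i) The norm on the torus is at most the Euclidean norm of any representative, so it suffices to work in $\mathbb R^d$. The first bound follows from the mean value theorem. The second follows from Taylor's theorem when $p\ge2$, and from the concavity of $t\mapsto t^{p/2}$, applied at $t=\|z\|^2$, when $p\le2$.

(ii) Since $F$ is a minimum of finitely many Lipschitz functions, at almost every configuration both $F$ and all of these functions are differentiable. There, the gradient of $F$ equals that of every minimiser. If two permutations were optimal, then $X_i-Y_j$ and $X_i-Y_{j'}$ would be parallel for some $i$ and some $j\ne j'$, which has probability zero.

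(iii) Let $\rho_i:=\min_j\|X_i-Y_j\|$. A union bound gives $\mathbb P(\rho_i\le t)\le Ct^d$, so $\mathbb E\rho_i^p\ge1/C$ and $\mathbb E\rho_i^{-2}\le C$. The claims follow from $F\ge\sum_i\rho_i^p$ and $w(X_i-Y_j)\le C\{1+\rho_i^{-1}+c(X_i-Y_j)\}$. ∎

**Lemma 10.** *Let $H$ be $F$ or $F_\Lambda$, and let $g(x,x')$ be its value as a function of two points of the same colour, with all other points fixed. Then $\iint g\,d\nu\,d\nu\ge0$ for every finite signed measure $\nu$ of total mass zero.*

*Moreover, regard $H$ as a function of $m$ points of the same colour, and let $\chi(x):=\int H(x,\cdot)\,d\lambda^{\otimes(m-1)}$. Then every probability measure $\mu$ on $\mathbb T$ satisfies*
$$
\int H\,d\mu^{\otimes m}\ge\int H\,d\lambda^{\otimes m}+m\int\chi\,d(\mu-\lambda).
$$

*Proof.* Suppose that the colour is red. Given $x_1,\dots,x_4\in\mathbb T$, regarded as distinct vertices, superimpose optimal perfect matchings for $g(x_1,x_2)$ and $g(x_3,x_4)$. These four vertices have degree one, and all others have degree two. The path starting at $x_1$ enters red vertices along edges of the second matching, so it ends at $x_3$ or $x_4$. Exchanging the two matchings along this path preserves their total cost. Hence
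$$
g(x_1,x_2)+g(x_3,x_4)\ge\min\{g(x_1,x_3)+g(x_2,x_4),\ g(x_1,x_4)+g(x_2,x_3)\}.
$$
Taking $x_4=0$, we see that the symmetric kernel $\tilde g(x,y):=g(x,y)-g(x,0)-g(y,0)$ satisfies $\tilde g(x,y)\ge\min\{\tilde g(x,z),\tilde g(y,z)\}$ for all $x,y,z$.

For each $t$, the relation $\tilde g(x,y)>t$ is therefore symmetric and transitive. On any finite set, its indicator matrix consists of disjoint diagonal blocks of ones, with zeros elsewhere, and so is positive semidefinite. Integrating over $t\ge\min\tilde g$ shows that the continuous kernel $\tilde g-\min\tilde g$ is positive semidefinite. As $\nu$ has total mass zero,
$$
\iint g\,d\nu\,d\nu=\iint(\tilde g-\min\tilde g)\,d\nu\,d\nu\ge0.
$$

For the second claim, we may assume that $m\ge2$. Put $\nu:=\mu-\lambda$ and $\mu_s:=\lambda+s\nu$ for $s\in[0,1]$. The polynomial $s\mapsto\int H\,d\mu_s^{\otimes m}$ has second derivative $m(m-1)\int H\,d\nu\,d\nu\,d\mu_s^{\otimes(m-2)}\ge0$, so it lies above its tangent at zero. ∎

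**Lemma 11.** *With $\psi$ and $\beta_j$ as in (9), we have $\psi(X_i)=c(u_i)+\beta_{\pi(i)}$ for every $i$.*

*Proof.* For $i=1$, both sides equal $F$. Let $i\ge2$. By (9), only the lower bound on $\psi(X_i)$ is needed. Superimpose $\pi$ on an optimal matching for $\psi(X_i)$, identify the two copies of $X_i$ in the latter, and delete the edge of $\pi$ at $X_i$. In the resulting bipartite multigraph, $X_1$ and $Y_{\pi(i)}$ have degree one and all other vertices have degree two. It thus consists of even cycles and one path of odd length from $X_1$ to $Y_{\pi(i)}$.

Taking alternate edges splits this multigraph into a perfect matching of all the points and a perfect matching of all the points except $X_1$ and $Y_{\pi(i)}$. Hence $F+\psi(X_i)-c(u_i)\ge F+\beta_{\pi(i)}$, as required. ∎
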